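# Geodesic necks and the Morse index in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided Morse index bounds under bubbling for extrinsic polyharmonic maps of every order in the critical dimension, for their viscous approximations, and for Sacks–Uhlenbeck maps. The target is an arbitrary closed manifold. For the approximations, the expected index stability inequality is false. The correct inequality, for necks of bounded length, includes the indices of the geodesics joining the bubbles. We deduce a min–max theorem with two-sided index bounds. We also exhibit targets on which the geodesic terms are unavoidable for every metric and every method of approximation.

## 1. Introduction

### Setting

Let $m\ge1$ and $n=2m$. Let $(M^n,g)$ be closed and connected, and let $N\subset\mathbb R^K$ be a smooth compact submanifold without boundary. Put $D^{2l}=\Delta^l$ and $D^{2l+1}=\nabla\Delta^l$. Fix $a_1,\dots,a_{m-1}\ge0$ and $a_m=1$, and set
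$$B(w)=\sum_{j=1}^m a_j\int_M|D^jw|^2,\qquad E(u)=\tfrac12B(u).$$
Critical points $u:M\to N$ of $E$ are called (extrinsic) *polyharmonic maps*. The cases $m=1,2$ give harmonic and biharmonic maps.

We allow lower order terms in order to include the conformally invariant energy of the round $S^n$, given by $\sum a_jx^j=\prod_{j=0}^{m-1}(x+j(n-1-j))$. In stereographic coordinates this energy is $\frac12\int_{\mathbb R^n}|D^mu|^2$. Its smooth critical points are called *bubbles*.

We study smooth critical points $u_k$ of either of the following sequences of functionals:

- **(V)** $E_k(u)=E(u)+\frac{\varepsilon_k^2}{2}\int_M|D^{m+1}u|^2$, where $0\le\varepsilon_k\to0$.
- **(SU)** $E_k(u)=\frac1{2\alpha_k}\int_M\big((1+|du|^2)^{\alpha_k}-1\big)$, where $m=1$ and $1<\alpha_k\to1$.

We write $\operatorname{Ind}$ for the Morse index and $\operatorname{Ind}^+$ for index plus nullity. Thus $\operatorname{Ind}^+$ is the largest dimension of a space on which the Hessian is nonpositive. For geodesics, both refer to variations with fixed endpoints.

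### Previous results

Suppose that $u_k$ bubbles to maps $\varphi_i$. *Index stability* is the statement that, for large $k$,
$$\sum_i\operatorname{Ind}(\varphi_i)\le\operatorname{Ind}(u_k)\le\operatorname{Ind}^+(u_k)\le\sum_i\operatorname{Ind}^+(\varphi_i).\tag{1.1}$$
Its main motivation is min–max theory. A homology class of degree $d$ gives critical points of the approximating functionals with $\operatorname{Ind}\le d\le\operatorname{Ind}^+$, and one wants both bounds in the limit.

The best results known to me are the following. They are quoted from memory, without access to the literature.

- For exact critical points, (1.1) was proved for harmonic maps by Yin [Y], and for conformally invariant problems on surfaces by Da Lio–Gianocca–Rivière [DGR]; see also Hirsch–Lamm. There are analogues for Willmore surfaces (Michelat–Rivière) and Yang–Mills fields (Gauvrit–Laurain).
- The source paper [M] treats biharmonic maps. It proposes polyharmonic maps, Sacks–Uhlenbeck approximations and the viscosity method as further directions.
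- For (SU), (1.1) is known for spheres (Da Lio–Rivière–Schlagenhauf [DRS]) and for homogeneous targets (Schlagenhauf [S]).
- The energy identity and no-neck property for polyharmonic maps are due to Ai–Yin [AY], following Liu–Yin for $m=2$.
- Necks of Sacks–Uhlenbeck sequences converge to geodesics (Chen–Tian, Moore, Li–Wang [LW]). Bounded index and positive Ricci curvature bound their length (Li–Liu–Wang). In dimension two, symmetry of the target removes them (Li–Zhu, Bayer–Roberts).

### New results

A *geodesic bubble tree* $\mathcal T$ is a finite rooted tree with the following data.

- The root carries a polyharmonic map $\varphi_0:M\to N$.
- Every other vertex carries a bubble $\varphi_i$. A constant bubble has at least two children.
- The edge $e$ from $i$ to its parent carries a geodesic $\gamma_e$, possibly constant, from $\varphi_i(\infty)$ to a point in the image of the parent map.

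A vertex is *retained* unless it is a constant bubble all of whose adjacent geodesics are constant. With sums over retained vertices and all edges, put $E(\mathcal T)=\sum E(\varphi_i)$ and
$$\operatorname{Ind}(\mathcal T)=\sum_i\operatorname{Ind}(\varphi_i)+\sum_e\operatorname{Ind}(\gamma_e),\qquad \operatorname{Ind}^+(\mathcal T)=\sum_i\operatorname{Ind}^+(\varphi_i)+\sum_e\operatorname{Ind}^+(\gamma_e).$$

We say that $N$ satisfies **(C)** if there is a length beyond which every geodesic segment has positive index. This holds if $\operatorname{Ric}_N>0$. We call $N$ *homogeneous* if it is an orbit of a compact subgroup of $O(K)$.

**Theorem 1.** *Let $u_k$ be smooth critical points of type (V) or (SU), with $\sup E_k(u_k)<\infty$. Pass to a subsequence with the decomposition of §3. Let $L_k$ be the total length of the curves traced by the spherical means of $u_k$ along the necks. The following hold for large $k$.*

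*(a) $\operatorname{Ind}^+(u_k)\le C(1+L_k)$.*

*(b) If $L_k$ is bounded, a subsequence converges to a geodesic bubble tree $\mathcal T$. Along it, $E_k(u_k)\to E(\mathcal T)$ and*
$$\boxed{\operatorname{Ind}(\mathcal T)\le\operatorname{Ind}(u_k)\le\operatorname{Ind}^+(u_k)\le\operatorname{Ind}^+(\mathcal T).}$$

*(c) If $N$ satisfies (C), then $\operatorname{Ind}(u_k)\ge L_k/C-C$. For these targets, (b) therefore applies exactly when the index is bounded.*

*(d) If $\varepsilon_k=0$ in (V), or if $N$ is homogeneous, then $L_k$ is bounded and all the $\gamma_e$ are constant.*

**Corollary 2.** *Index stability (1.1), summed over the base map and the nonconstant bubbles, holds for polyharmonic maps of every order into every closed target. In particular, $\operatorname{Ind}^+$ is bounded on every set of polyharmonic maps $M\to N$, or of bubbles, with bounded energy.*

This is immediate from (b) and (d). The case $m=2$ is the closed-domain form of the extrinsic theorem of [M].

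Let $X=H^{m+1}(M,N)$, which is homotopy equivalent to $C^0(M,N)$. For a nonzero class $\mathfrak a\in H_d(X)$ with field coefficients, define the width
$$W(\mathfrak a)=\inf_{z\in\mathfrak a}\ \max_{\operatorname{supp}z}E .$$

**Theorem 3.** *Suppose $N$ satisfies (C) or is homogeneous. Then there is a geodesic bubble tree $\mathcal T$, obtained as a limit of min–max critical points of type (V), such that*
$$E(\mathcal T)=W(\mathfrak a),\qquad \operatorname{Ind}(\mathcal T)\le d\le\operatorname{Ind}^+(\mathcal T).$$
*If $N$ is homogeneous, there are no geodesic terms, and $W(\mathfrak a)\to\infty$ as $d\to\infty$.*

**Theorem 4.** *The geodesic terms cannot be omitted.*

*(a) Let $M=S^n$, and let $N=(S^n\times S^{n+1})\#(S^n\times S^{n+1})$ have any embedding. There are nonzero classes $\mathfrak a_j\in H_{nj+1}(X;\mathbb R)$ with $\sup_jW(\mathfrak a_j)<\infty$. For large $j$, every bubble tree of energy $W(\mathfrak a_j)$ satisfies $\sum_i\operatorname{Ind}^+(\varphi_i)<nj+1$.*

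*(b) Inequality (1.1) fails, by arbitrarily large amounts and with bounded neck length, for (V) in every even dimension and for (SU).*

I do not treat intrinsic energies or degenerating domains. When $L_k\to\infty$, I claim only (a) and (c) of Theorem 1.

Three ideas are borrowed. Normalising variations by a weight comes from [DGR]. Removing the logarithmic mode by a Pohozaev identity is as in [AY]. The Sacks–Uhlenbeck neck speed $\sqrt{\alpha-1}$ comes from [LW].

## 2. Preliminaries

Constants may depend on the sequence but not on $k$. We pass to subsequences freely and often omit $k$. *Strong* convergence means $C^\infty_{\rm loc}$ in (V) and $C^1_{\rm loc}$ in (SU). In (V) put $\rho=1$. In (SU) put $\rho=(1+|du|^2)^{\alpha-1}$ and $\varepsilon=0$.

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

### Hardy's inequality

Elliptic estimates and the Sobolev and Hardy inequalities give, for all $x_0\in M$,
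$$\|dw\|_{L^n}^2+\sum_{j=1}^m\int_M\operatorname{dist}(x,x_0)^{2j-n}|\nabla^jw|^2\le CB(w).\tag{2.1}$$
Write normal coordinates at $x_0$ as $x=e^t\theta$. Near $x_0$, the sum in (2.1) is equivalent to the squared $L^2(dt\,d\theta)$ norm of the cylindrical derivatives of orders $1,\dots,m$. This norm is invariant under dilation and inversion. Hence a weak $H^m_{\rm loc}(\mathbb R^n)$ limit of rescalings of functions with bounded $B$ belongs to $H^m(S^n)$.

The *logarithmic cutoffs* $1-\chi(2+t/l)$ vanish near $x_0$ and tend to $1$ in $H^m$ as $l\to\infty$.

### Variation formulas

Let $\pi$ be the nearest point projection onto $N$, let $\Pi$ be the tangential projection, and let $A$ be the second fundamental form. Geodesics satisfy $\gamma''=A(\gamma',\gamma')$. Define
$$F=\sum_ja_j(-\Delta)^ju+\varepsilon^2(-\Delta)^{m+1}u\quad\text{in (V)},\qquad F=-\operatorname{div}(\rho\,du)\quad\text{in (SU)}.$$
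A map $u$ is critical exactly when $F\perp T_uN$. Differentiating $E_k(\pi(u+sw))$ twice gives the Hessian on tangent fields:
$$Q_k(w)=B_k(w)+\int_M\langle F,A_u(w,w)\rangle,\qquad B_k\ge B.\tag{2.2}$$
Here $B_k(w)=B(w)+\varepsilon^2\int|D^{m+1}w|^2$ in (V), while in (SU)
$$B_k(w)=\int\rho\Big(|dw|^2+2(\alpha-1)\frac{\langle du,dw\rangle^2}{1+|du|^2}\Big).$$
The index form of a geodesic, with derivatives taken in $\mathbb R^K$, is
$$I_\gamma(\xi)=\int|\xi'|^2-\langle\gamma'',A(\xi,\xi)\rangle .$$

Put $\mathcal N_j(u)=\Pi^\perp(u)(-\Delta)^ju$. Differentiating $\Pi^\perp(u)du=0$ shows that $\mathcal N_j(u)$ is a sum of contractions of terms
$$f(u)\,\nabla^{i_1}u\otimes\dots\otimes\nabla^{i_q}u,\qquad q\ge2,\quad i_l\ge1,\quad \textstyle\sum i_l=2j.$$
In (V) the equation reads $F=\sum a_j\mathcal N_j(u)+\varepsilon^2\mathcal N_{m+1}(u)$. On a unit-size ball where $|du|\le C$, the Gagliardo–Nirenberg product inequality applied to $du$ gives
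$$\|\mathcal N_j(u)\|_{W^{s,p}}\le C\|du\|_{W^{s+2j-2,p}}.\tag{2.3}$$
In (SU) the equation gives
$$F=-\rho A(du,du),\qquad|\Delta u-A(du,du)|\le2(\alpha-1)|\nabla^2u|.\tag{2.4}$$

### Uniform local estimates

**Lemma 2.1.** *There are $r_0,\eta_0>0$ such that the following hold for $r\le r_0$ and large $k$.*

*(i) If $r|du|\le1$ on $B_r$, its rescaling $\tilde u$ to $B_1$ satisfies*
$$\|d\tilde u\|_{C^l(B_{1/2})}\le C_l\|d\tilde u\|_{L^2(B_1)}\ \text{ in (V)},\qquad \|d\tilde u\|_{W^{1,4}(B_{1/2})}\le C\|d\tilde u\|_{L^2(B_1)}\ \text{ in (SU)}.$$

*(ii) If $\int_{B_{2r}}|du|^n\le\eta_0$, then $r|du|\le4$ on $B_r$.*

*(iii) $1\le\rho\le C$.*

*Parts (i) and (ii) hold for bubbles on $\mathbb R^n$ with no restriction on $r$.*

*Proof.* (i) Let $w$ be $\tilde u$ minus its mean. In (V), the rescaled operator $L$ is $(-\Delta)^m+\lambda^2(-\Delta)^{m+1}$ plus lower powers of $\Delta$ with bounded coefficients, where $\lambda=\varepsilon/r$. Put $|f|_s=\|f\|_{H^s}+\lambda^2\|f\|_{H^{s+2}}$. For compactly supported $f$,
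$$|f|_{s+n}\le C_s\big(\|Lf\|_{H^s}+|f|_{s+n-1}\big),$$
uniformly in $\lambda\in[0,\infty)$. For $s=0$ and the flat metric, this is Plancherel's theorem. It persists for nearly flat metrics, and follows for all integers $s\ge0$ by differentiation.

By (2.3), $\|Lw\|_{H^s(B_b)}\le C|w|_{s+n-1,B_b}$. Cutting off and interpolating gives, for $\frac12\le a<b\le1$,
$$|w|_{s+n,B_a}\le\tfrac12|w|_{s+n,B_b}+C(b-a)^{-C}(1+\lambda^2)\|w\|_{L^2(B_1)}.$$
The standard iteration lemma removes the first term on the right. Divide by $1+\lambda^2$ and apply the Sobolev and Poincaré inequalities.

In (SU), we have $|\Delta w|\le C|dw|+2(\alpha-1)|\nabla^2w|$. The last term is absorbed in the interior $W^{2,4}$ estimate, as in [SU].

(ii) Maximise $(2r-|x|)|du(x)|$. If the maximum exceeds $4$ at $y$, then (i) applies on $B_s(y)$ with $s=1/(2|du(y)|)$. It gives $\frac12\le C\eta_0^{1/n}$, which is false for small $\eta_0$.

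(iii) In (SU), suppose $\lambda=\max|du|$ is large. By (i), $|du|\ge\lambda/2$ on a ball of radius $1/(C\lambda)$. The energy bound then gives $\lambda^{2\alpha-2}\le C$. ∎

### The Pohozaev identity

The flat operators $\mathcal D=|x|^mD^m$ and $P=|x|^n(-\Delta)^m$ are invariant under translation in $t$. Since $\Delta|x|^s=s(s+n-2)|x|^{s-2}$, they act on functions of $t$ by
$$\mathcal D=p(\partial_t)\partial_t,\qquad P=-\partial_t^2\prod_{i=1}^{m-1}(4i^2-\partial_t^2).\tag{2.5}$$
For odd $m$, the first expression is multiplied by the unit radial vector. Here $p$ is a polynomial with $p(0)^2=\prod_{i=1}^{m-1}4i^2$. Put $\kappa=|S^{n-1}|\,p(0)^2>0$.

Let $\chi_\tau=\chi(t-\tau)$. Testing the equation with the tangent field $\chi_\tau u_t$ gives
$$H_k(\tau)=\Theta_k(\tau)+O(e^{2\tau}+\varepsilon^2),\tag{2.6}$$
with the following terms.

In (SU), (2.6) is the usual inner variation formula, using $\rho\le C$, with
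$$\Theta_k=\Big(1-\frac1\alpha\Big)\int\chi_\tau\rho|du|^2,\qquad H_k=-\int\chi_\tau'\,\rho\Big(|u_t|^2-\frac{|u_t|^2+|u_\theta|^2}{2\alpha}\Big)dt\,d\theta .$$

In (V), the flat identity $D^j(x\cdot\nabla u)=(x\cdot\nabla+j)D^ju$ and integration by parts give
$$\Theta_k=\varepsilon^2\int\chi_\tau|D^{m+1}u|^2dx,$$
$$H_k=\int\Big(\tfrac12\chi_\tau'|\mathcal Du|^2-\langle\mathcal Du,[\mathcal D,\chi_\tau]u_t\rangle\Big)dt\,d\theta+\varepsilon^2e^{-2\tau}H'.$$
Here $H'$ is a fixed quadratic form in the cylindrical derivatives of orders $1,\dots,m+1$ on $[\tau,\tau+1]\times S^{n-1}$.

To check the error in (V), note that $e^{-2t}g$ differs from the product metric by $O(e^{2t})$, together with all derivatives. The terms with $j<m$ also carry a factor $O(e^{2t})$. After the same integration by parts, the error is at most
$$C\int_{t\le\tau+1}\Big(e^{2t}\sum_{j=1}^m|\nabla_{\rm cyl}^ju|^2+\varepsilon^2\sum_{j=1}^{m+1}|\nabla_{\rm cyl}^ju|^2\Big)dt\,d\theta .$$
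This is $O(e^{2\tau}+\varepsilon^2)$, by (2.1) and $\varepsilon^2\|\nabla^{m+1}u\|_2^2\le C$. There is no error for the flat energy without lower order terms.

On the function $\xi t$, the integral in the formula for $H_k$ in (V) equals $\frac12\kappa|\xi|^2$. In (SU), the bracket in $H_k$ tends to $\frac12|\xi|^2$. This proves the following observation.

**(P)** *Suppose $\varepsilon_ke^{-\tau_k}\to0$ and $(u_k(\tau_k+\cdot)-\mathrm{const})/\lambda_k\to h$ strongly near $[0,1]\times S^{n-1}$. If $h=\mathrm{const}+\xi t$, all limit points of $H_k(\tau_k)/\lambda_k^2$ lie in $[|\xi|^2/C,C|\xi|^2]$. If $\xi\ne0$, they remain positive for all $h$ sufficiently $C^m$-close to such a function.*

## 3. The bubble decomposition

A *scale* is a sequence $(x_k,r_k)$ with $x_k\in M$ and $r_k\to0$. Its rescaled maps are $\tilde u_k(y)=u_k(\exp_{x_k}(r_ky))$.

**Lemma 3.1.** *Along a subsequence, $\tilde u_k$ converges strongly off a finite set to a bubble $\varphi$. If $\varphi$ is nonconstant, then $\int|d\varphi|^n\ge\eta_0$ and $\varepsilon_k/r_k\to0$.*

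*Proof.* By (2.1) and Lemma 2.1, we have convergence off a finite set to some $\varphi\in H^m(S^n,N)$. Let $\varepsilon_k/r_k\to\lambda\in[0,\infty]$.

Suppose $\lambda=0$. Then $\Delta^m\varphi\perp T_\varphi N$ off the finite set. For smooth $\psi$, multiply $\Pi(\varphi)\psi$ by logarithmic cutoffs at these points and at infinity. The products converge weakly in $H^m(S^n)$, since $H^m\cap L^\infty$ is an algebra. Thus $\varphi$ is weakly polyharmonic in every stereographic chart.

Weakly polyharmonic $H^m$ maps from domains in $\mathbb R^{2m}$ to $N$ are smooth. This is due to Hélein for $m=1$, Wang for $m=2$, and Gastel–Scheven [GS] in general. The lower bound on $\int|d\varphi|^n$ follows from Lemma 2.1(ii) with $r\to\infty$.

Suppose $\lambda>0$. We have $\int|\nabla^{m+1}\tilde u_k|^2\le Cr_k^2/\varepsilon_k^2$. Hence $|d\tilde u_k|^n$ cannot concentrate, and convergence is strong on all of $\mathbb R^n$. If $\lambda=\infty$, then $\nabla^{m+1}\varphi=0$. If $\lambda<\infty$, apply the flat identity (2.6) to $\varphi$ and let $\tau\to\infty$. The annulus terms vanish in the limit, by (2.1) and $\nabla^{m+1}\varphi\in L^2$, so $D^{m+1}\varphi=0$. In either case the bounded map $\varphi$ is constant. ∎

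Call a scale *active* if its limit is nonconstant. Write $(x_k,r_k)\preceq(x_k',r_k')$ if $r_k+\operatorname{dist}(x_k,x_k')=O(r_k')$. Two scales are *equivalent* if each precedes the other. We always arrange that the relevant ratios converge in $[0,\infty]$.

Inequivalent active scales carry disjoint portions of $\int|du_k|^n$, each at least $\eta_0/2$. We can therefore choose a finite family of them to which no further active scale can be added along any subsequence.

For each incomparable pair with $\operatorname{dist}(x_k,x_k')\to0$, add the scale $(x_k,\operatorname{dist}(x_k,x_k'))$, unless an equivalent one is already present. Finally add a root, of radius $1$, above all scales.

The scales above any given scale are totally ordered, so we obtain a tree with vertices $(x_k^i,r_k^i)$. Its nonroot leaves are active. Each added scale has a constant limit and at least two children. Distinct children of a vertex converge to distinct points of its rescaled domain, since otherwise an added scale would lie strictly between them and the vertex. We call these points *nodes*.

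Put
$$\sigma_k(x)=\min\Big\{1,\ \min_i\big(r_k^i+\operatorname{dist}(x,x_k^i)\big)\Big\}.$$
Then
$$\sigma_k|du_k|\le C,\qquad\varepsilon_k/\min\sigma_k\to0.\tag{3.1}$$
Indeed, if $\max\sigma_k|du_k|\to\infty$, rescale by $1/|du_k|$ at a maximum point. As $\sigma_k$ is $1$-Lipschitz, Lemma 2.1(i) produces a new active scale, contrary to maximality. The second assertion follows from Lemma 3.1.

Fix a large $R$. For the edge $e$ from $i$ to its parent $i'$, the *neck* is the annulus about $x_k^i$ given by
$$\mathcal C_e=[t_-,t_+]\times S^{n-1},\qquad e^{t_-}=Rr_k^i,\quad e^{t_+}=r_k^{i'}/R .$$
Write
$$T_e=t_+-t_-\to\infty,\qquad \delta(t)=\min(t-t_-,\,t_+-t).$$
A bar denotes the spherical mean, so that $L_k=\sum_e\int_{t_-}^{t_+}|\bar u_k'|\,dt$. By maximality, $u_k(t_k+\cdot)$ subconverges to a constant whenever $\delta(t_k)\to\infty$.

The complement of the necks consists of one *thick part* for each vertex. Use the metric $\hat g=\sigma_k^{-2}g$, with volume $d\hat V$. In this metric the thick parts are uniformly bi-Lipschitz to fixed compact connected domains. On a neck, $\sigma_k=e^t(1+O(e^{t_--t}))$. The necks are thus uniformly bi-Lipschitz to product cylinders, and radial distances in them equal $|t-t'|+O(1)$.

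## 4. Analysis of the necks

For the edge $e$ above the vertex $i$, define
$$v_e=\frac{\varepsilon_k}{\min_{j\preceq i}r_k^j}\quad\text{in (V)},\qquad v_e=\sqrt{\alpha_k-1}\quad\text{in (SU)}.$$
Then $v_e\to0$. On $\mathcal C_e$ we have
$$\Theta_k(\tau)\le Cv_e^2,\qquad\text{and}\qquad\Theta_k(\tau)\ge v_e^2/C\ \text{ if }\tau-t_-\ge C.\tag{4.1}$$
In (SU) this follows from the energy bound and the presence of a nonconstant bubble inside the neck. In (V), the upper bound follows by integrating $|D^{m+1}u|^2\le C\sigma_k^{-n-2}$. The lower bound comes from the smallest scale below $e$, whose nonconstant bubble has $D^{m+1}\varphi\not\equiv0$.

Let $\ell_e=\lim v_eT_e\in[0,\infty]$. Retain the root, the active vertices, and the endpoints of edges with $\ell_e>0$. This will agree with the definition in §1.

Let $d_k$ be the $\hat g$-distance to the retained thick parts. Fix $\beta=\frac34$ and define
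$$\omega_k=e^{-\beta d_k}+\sum_ev_e\,e^{-\beta\operatorname{dist}_{\hat g}(\cdot,\mathcal C_e)}.$$
The function $\log\omega_k$ is $\beta$-Lipschitz for $\hat g$. Moreover
$$\sigma_k\le C\omega_k\ \text{ on }M,\qquad v_e\le\omega_k\le v_e+Ce^{-\beta\delta}\ \text{ on }\mathcal C_e.\tag{4.2}$$
For the first inequality, note that the distance to the root's thick part is at most $\log(1/\sigma_k)+C$.

### Linearisation

Rescale either at a constant nonroot vertex, or at a radius $e^{t_k}$ in a neck with $\delta(t_k)\to\infty$. Let $\Sigma\subset\mathbb R^n$ be the set of nodes in the first case, and $\{0\}$ in the second.

Suppose that $\lambda_k\to0$ and that $h_k=(\tilde u_k-\mathrm{const})/\lambda_k$ is locally bounded in $C^1(\mathbb R^n\setminus\Sigma)$. By Lemma 2.1(i), a subsequence converges strongly to some $h$. The nonlinear terms in the equation are $O(\lambda_k^2)$, and the rescaled regularisation parameters tend to zero. Hence $\Delta^mh=0$ off $\Sigma$.

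Suppose also that $|dh|\le C|y-q|^{-1-\beta}$ near each $q\in\Sigma$, and $|dh|\le C|y|^{\beta-1}$ at infinity. Then
$$h=\mathrm{const}+\sum_{q\in\Sigma}\xi_q\log|y-q|.\tag{4.3}$$
To see this, note that $h=O(|y-q|^{-\beta})$ with $\beta<1$. A cutoff argument shows that, near $q$, the distribution $\Delta^mh$ annihilates test functions vanishing at $q$. It is therefore a multiple of the Dirac mass. After subtracting logarithmic fundamental solutions, we have an entire polyharmonic function of sublinear growth, which is constant.

**Proposition 4.1.** *We have $\sigma_k|du_k|\le C\omega_k$ on $M$.*

*Proof.* Otherwise, let $z_k$ maximise $\sigma_k|du_k|/\omega_k$, with maximum tending to infinity. Put $\lambda_k=(\sigma_k|du_k|)(z_k)$. By (3.1), $\omega_k(z_k)\to0$, so $d_k(z_k)\to\infty$.

Thus $z_k$ either stays at bounded $\hat g$-distance from the thick part of a constant vertex, or lies in a neck with $\delta\to\infty$. In both cases $\lambda_k\to0$. Rescale accordingly. By maximality,
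$$\sigma_k|du_k|\le\lambda_k\,e^{\beta\operatorname{dist}_{\hat g}(\cdot,z_k)}.$$
This gives the growth conditions above. The limit $h$ is nonconstant, by the choice of $\lambda_k$, and has the form (4.3).

Choose $q$ with $\xi_q\ne0$. Apply (2.6) on a small fixed rescaled annulus about $q$. This annulus lies in a neck $\mathcal C_e$ at bounded distance from $z_k$. By (4.1) and (4.2), the right side of (2.6) is $O(\omega_k(z_k)^2)=o(\lambda_k^2)$. If the annulus is small enough, $h$ is close to $\mathrm{const}+\xi_qt$ on it. This contradicts (P). ∎

Lemma 2.1(i) now gives $\sigma_k^j|\nabla^ju_k|\le C_j\omega_k$ in (V). In (SU), second cylindrical derivatives are $O(\omega_k)$ in $L^4$ on unit cylinders. In both cases
$$|F|\,dV_g\le C\omega_k^2\,d\hat V,\tag{4.4}$$
and the energy density satisfies the same bound.

The root limit $\varphi_0$ is smooth across its nodes. Indeed, near a node, $\varphi_0=\mathrm{const}+O(|x|^\beta)$, and its equation has right side $O(|x|^{3/2-n})$. The equation therefore holds across the node in distributions. Its right side lies in $L^p$ for some $p>n/(n-1)$, so $\varphi_0\in W^{n,p}\subset C^1$. Elliptic regularity and (2.3) then gain one derivative at each step.

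**Proposition 4.2.** *Let $v=v_e>0$. Suppose $[t_k,t_k+\ell_k/v]\subset[t_-,t_+]$ and $\ell_k\to\ell\in(0,\infty)$. Put $s=v(t-t_k)$. Along a subsequence, there are a geodesic $\gamma:[0,\ell]\to N$ and a constant $\rho_*\in[1,C]$ with the following properties.*

*(i) $1/C\le|\gamma'|\le C$, where $C$ does not depend on the chosen segments.*

*(ii) Locally uniformly for $s\in(0,\ell)$,*
$$u\to\gamma,\qquad u_t/v\to\gamma',\qquad\nabla_\theta u/v\to0,\qquad\rho\to\rho_*.$$
*In (V), all cylindrical derivatives of $u$ of order at least two are $o(v)$.*

*(iii) The function $v^{-2}e^{nt}F$ is locally bounded in $s$, and its spherical mean converges weakly to $-\rho_*p(0)^2\gamma''$.*

*Proof.* Work on a compact $s$-interval in $(0,\ell)$. There $\delta\ge c/v$, so $e^{-\delta}$ is smaller than every power of $v$, and $\omega_k\le2v$.

Linearise at any sequence of points of this region, with $\lambda_k=v$. By (4.3) the limit is $\mathrm{const}+\xi t$. By (2.6), (4.1) and (P), we have $1/C\le|\xi|\le C$. Since the points were arbitrary, $|\bar u'|$ is comparable to $v$ throughout the region. Likewise $u_t-\bar u'$, $\nabla_\theta u$ and, in (V), all higher derivatives are uniformly $o(v)$.

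In (SU), it follows that $\log(1+|du|_g^2)$ oscillates by $O(1/v)$ on the region. Since $\alpha-1=v^2$, the function $\rho$ subconverges to a constant $\rho_*$.

Let $\gamma_k(s)=\bar u(t_k+s/v)$. These curves are locally uniformly Lipschitz, and subconverge to a curve $\gamma$ in $N$.

In (V), $Pu=e^{nt}F+O(e^{-2\delta})$. Averaging gives $P\bar u=O(v^2)$. Apply the maximum principle successively to the factors $4i^2-\partial_t^2$ in (2.5), on nested $s$-intervals. The boundary contributions are $O(e^{-c/v})$, so $\bar u''=O(v^2)$. Hence $\gamma_k\to\gamma$ in $C^1_{\rm loc}$. Also
$$v^{-2}P\bar u=-\partial_s^2\prod_{i=1}^{m-1}(4i^2-v^2\partial_s^2)\gamma_k\longrightarrow-p(0)^2\gamma''$$
in distributions. Together with (4.4), this gives (iii).

In (SU), (2.4) gives $-\Delta_{\rm cyl}u=e^{2t}F/\rho+O(v^3)$ in $L^4$ on unit cylinders. Averaging shows that $\gamma_k$ is bounded in $W^{2,4}_{\rm loc}$. We again obtain $C^1_{\rm loc}$ convergence and (iii).

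Finally, $F\perp T_uN$ and $u\to\gamma$. By (iii), $\gamma''$ is normal to $N$. Thus $\gamma$ is a geodesic. ∎

Applying Proposition 4.2 to arbitrary segments shows that $|\bar u'|\ge v_e/C$ wherever $\delta\ge1/v_e$, for large $k$. With Proposition 4.1, this gives
$$C^{-1}\Big(1+\sum_ev_eT_e\Big)\le1+L_k\le C\Big(1+\sum_ev_eT_e\Big).\tag{4.5}$$

## 5. Proof of Theorem 1

### Test fields on a neck

In the setting of Proposition 4.2, let $\xi$ be a smooth tangent field along $\gamma$, compactly supported in $(0,\ell)$. Put
$$w_k=v^{-1/2}\,\Pi(u_k)\,\xi(s).$$
Since $\Pi(\gamma)\xi=\xi$, part (ii) gives $\partial_tw_k=v^{1/2}(\xi'+o(1))$. All other cylindrical derivatives occurring in $B_k$ are $o(v^{1/2})$. The viscous and lower order terms carry factors tending to zero. Using $dt=ds/v$, (2.5) and part (iii), we obtain
$$Q_k(w_k)\longrightarrow\rho_*\kappa\,I_\gamma(\xi).\tag{5.1}$$

### Part (c)

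By (C) and Proposition 4.2(i), there is $\ell_0$ such that every limit geodesic with $\ell=\ell_0$ has positive index. For large $k$, every subcylinder of $\mathcal C_e$ of length $\ell_0/v_e$ then supports a negative direction. Otherwise a sequence of exceptions would contradict (5.1).

Fields with disjoint supports are $Q_k$-orthogonal. Hence $\operatorname{Ind}(u_k)\ge\sum_e\lfloor v_eT_e/\ell_0\rfloor$, and (4.5) proves (c).

### Part (a)

Put $\|w\|_k^2=\int|w|^2\omega_k^2\,d\hat V$. By (4.4) and (2.1),
$$Q_k(w)\ge B(w)-C\|w\|_k^2,\qquad\int|dw|_{\hat g}^2\,d\hat V\le CB(w).\tag{5.2}$$

Fix a small $\eta$ and a large $S$. On each neck, require $\bar w$ to vanish at both ends and at intermediate points spaced at most $\eta/v_e$ apart. The Poincaré inequalities on intervals and on $S^{n-1}$ give, in cylindrical norms,
$$v_e^2\int_{\mathcal C_e}|w|^2+\int_{\delta\ge S}e^{-2\beta\delta}|w|^2\le C\big(\eta^2+v_e^2+Se^{-2\beta S}\big)\int_{\mathcal C_e}|dw|^2.$$
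The thick parts, together with the collars $\{\delta\le S\}$, are uniformly bi-Lipschitz to fixed compact domains. On them, a number of further linear conditions independent of $k$ ensures $\int|w|^2\le\eta\int|dw|^2$.

For suitable fixed $\eta$ and $S$, (4.2) and (5.2) show that $Q_k$ is positive definite on the resulting subspace. Its codimension is at most $C(1+\sum v_eT_e)$. Now (4.5) proves (a).

### Part (b): the limit and the lower bound

By (4.5), all $\ell_e$ are finite. In (SU), this gives
$$\log(1/\min\sigma_k)\le C+\sum_eT_e=O\big((\alpha_k-1)^{-1/2}\big).$$
By (3.1), $\rho\to1$ uniformly on $M$.

If $\ell_e>0$, apply Proposition 4.2 to the whole neck to obtain $\gamma_e:[0,\ell_e]\to N$. By Proposition 4.1, the oscillation of $u_k$ on each component of $\{S\le\delta\le\eta/v_e\}$ is at most $C(e^{-\beta S}+\eta)+o(1)$. So $\gamma_e$ joins the two adjacent vertex maps. If $\ell_e=0$, the same estimate shows that these maps meet, and we take $\gamma_e$ constant. This defines $\mathcal T$ and the meaning of convergence to it.

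Let $K_k(S)$ consist of the retained thick parts and their adjacent collars of $t$-length $S$. Convergence to the vertex maps is strong there, after rescaling. The energy outside $K_k(S)$ is at most
$$Ce^{-2\beta S}+C\sum_ev_e^2(1+T_e)=Ce^{-2\beta S}+o(1).$$
Hence $E_k(u_k)\to E(\mathcal T)$.

Using logarithmic cutoffs, choose a maximal negative space for each $\varphi_i$ consisting of smooth fields that vanish near the nodes and, for bubbles, near infinity. Transplant these fields to $M$ and apply $\Pi(u_k)$. Their Hessians converge, by strong convergence of the maps.

For each $\gamma_e$, choose a maximal negative space of compactly supported fields and use (5.1). Fields from different vertices and edges have disjoint supports for large $k$. Thus $\operatorname{Ind}(u_k)\ge\operatorname{Ind}(\mathcal T)$.

### Part (b): the upper bound

Let $w_k$ be tangent fields with $\|w_k\|_k=1$ and $Q_k(w_k)\le0$. By (5.2), $B(w_k)\le C$. We construct a nonzero limit on $\mathcal T$ on which the limiting Hessian is nonpositive.

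**Step 1: limits at the vertices.** On retained thick parts, $\omega_k\ge1$. By (2.1) and Poincaré's inequality, the rescalings of $w_k$ at a retained vertex subconverge weakly in $H^m_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit $w_i$ is an $H^m$ tangent field along $\varphi_i$, defined on $M$ or on $S^n$.

**Step 2: limits on the edges.** Divide $M$ into cells, namely thick parts and cylinders of length about one. Join any cell $Z$ to a retained thick part by a chain of at most $C(1+\inf_Zd_k)$ cells. Poincaré's inequality on adjacent cells, Cauchy–Schwarz and (5.2) give
$$\int_Z|w_k|^2\,d\hat V\le C\big(1+\inf_Zd_k\big).\tag{5.3}$$

For an edge with $\ell_e>0$, put $v=v_e$ and
$$\xi_k(s)=v^{1/2}\,\bar w_k(t_-+s/v).$$
Then $\int|\xi_k'|^2ds=\int|\bar w_k'|^2dt\le C$. Both endpoints of $e$ are retained, so (5.3) gives
$$|\xi_k(s)|^2\le C\big(v+\min(s,\,vT_e-s)\big).$$
Thus $\xi_k$ subconverges to a field $\xi_e\in H^1_0(0,\ell_e)$. Furthermore,
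$$\int|v^{1/2}(w_k-\bar w_k)|^2\,ds\,d\theta\le Cv^2\int|\nabla_\theta w_k|^2\,dt\,d\theta\to0.$$
Hence $v^{1/2}w_k\to\xi_e$ in $L^2_{\rm loc}(ds\,d\theta)$. In particular, $\xi_e$ is tangent along $\gamma_e$.

**Step 3: no mass is lost.** For $\ell_e>0$, call $\{\delta\ge\eta/v_e\}$ the *middle* of $\mathcal C_e$. Let $G_k$ be the complement of $K_k(S)$ and of all these middles. We claim that
$$\limsup_k\int_{G_k}|w_k|^2\omega_k^2\,d\hat V\le C\big(Se^{-2\beta S}+\eta^2\big).\tag{5.4}$$
By (5.3), it suffices to integrate $1+d_k$ against the square of each summand of $\omega_k$.

The summand $e^{-\beta d_k}$ contributes at most $CSe^{-2\beta S}$, because the sets $\{j\le d_k\le j+1\}$ have uniformly bounded volume.

The summand of an edge with $\ell_e>0$ contributes at most
$$Cv_e^2\Big(1+\int_0^{\eta/v_e}(1+\delta)\,d\delta\Big)\le C\eta^2+o(1).$$

Now let $\ell_e=0$. Descend from $e$ towards the smallest scale below it, stopping at the first retained vertex. Every edge $e'$ traversed has $v_{e'}=v_e$, by the definition of the speeds. It also has $\ell_{e'}=0$, by the definition of retained vertices. Therefore $v_e\max_{\mathcal C_e}d_k\to0$. The summand of $e$ contributes at most
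$$Cv_e^2(1+T_e)\big(1+\max_{\mathcal C_e}d_k\big)=o(1).$$
This proves (5.4).

On the middles, $\omega_k\le2v_e$. If all $w_i$ and $\xi_e$ vanished, Steps 1 and 2 and (5.4) would give $\|w_k\|_k\to0$. So the limit is nonzero.

**Step 4: lower semicontinuity.** In (2.2), replace $B_k$ by the smaller form $B$, and discard its nonnegative density on $G_k$. The potential term on $G_k$ is controlled by (4.4) and (5.4).

On $K_k(S)$, the potential term converges and the principal term is weakly lower semicontinuous.

On the middle of a neck, Proposition 4.2(iii) and Step 2 show that the potential term converges to
$$-\kappa\int_\eta^{\ell_e-\eta}\langle\gamma_e'',A(\xi_e,\xi_e)\rangle\,ds.$$
Replacing $g$ by the flat metric in the principal term costs $o(1)$, by (2.1). Jensen's inequality on spheres, applied to the radial component when $m$ is odd, then bounds that term below by
$$|S^{n-1}|\int|p(v_e\partial_s)\xi_k'|^2ds-o(1).$$
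Since $p(v_e\partial_s)\xi_k'\to p(0)\xi_e'$ in distributions, the lower limit is at least $\kappa\int_\eta^{\ell_e-\eta}|\xi_e'|^2$.

Letting $S\to\infty$ and $\eta\to0$ gives
$$\sum_iQ_{\varphi_i}(w_i)+\kappa\sum_eI_{\gamma_e}(\xi_e)\le0,\tag{5.5}$$
where $Q_{\varphi_i}$ is the Hessian at $\varphi_i$.

**Step 5: counting dimensions.** Suppose $\operatorname{Ind}^+(u_k)\ge q$ along a subsequence. Choose $\|\cdot\|_k$-orthonormal fields $w_k^1,\dots,w_k^q$ spanning a space on which $Q_k\le0$. Pass to a subsequence along which each has the limits above.

Taking limits of linear combinations defines a linear map from $\mathbb R^q$ to the fields on $\mathcal T$. It is injective by Step 3, and (5.5) holds on its image. Hence $q\le\operatorname{Ind}^+(\mathcal T)$. This proves (b).

### Part (d)

By (4.5), it suffices to show that every $\ell_e$ is zero. If $\varepsilon_k=0$ in (V), then $v_e=0$.

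Let $N$ be an orbit of $\mathsf G\subset O(K)$, and suppose $\ell_e>0$. Take a segment as in Proposition 4.2, and let $\tau$ be its midpoint. For a skew matrix $J$ in the Lie algebra of $\mathsf G$, test the equation with the tangent field $\chi_\tau Ju$.

Since $\langle D^ju,JD^ju\rangle=0$, only terms containing a derivative of $\chi_\tau$ remain. Divide by $v_e$ and use Proposition 4.2(ii) and (2.5). In the limit,
$$-\rho_*\kappa\,\langle\gamma',J\gamma\rangle=0$$
at the midpoint. The vectors $J\gamma$ span $T_\gamma N$, so $\gamma'=0$. This contradicts Proposition 4.2(i), and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

We use the following classical theorem of Lazer–Solimini and Viterbo; see [G].

> Let $f$ be a smooth function, bounded below, on a complete Hilbert manifold. Suppose that $f$ satisfies the Palais–Smale condition and has Fredholm Hessians at its critical points. Then the min–max level of a nonzero homology class of degree $d$ contains a critical point with $\operatorname{Ind}\le d\le\operatorname{Ind}^+$.

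Fix $\varepsilon>0$ and put $q=m+1$. Since $q>n/2$, the space $X$ is a closed smooth submanifold of $H^q(M,\mathbb R^K)$. The functional $E_\varepsilon$ of (V) is smooth on $X$. We check the other hypotheses.

**Palais–Smale condition.** A Palais–Smale sequence $u_l$ is bounded in $H^q$. It subconverges weakly and uniformly to some $u\in X$. For nearby $y,z\in N$,
$$\Pi^\perp(y)(y-z)=\Gamma(y,z)(y-z),\qquad\Gamma(y,z)=\Pi^\perp(y)\int_0^1D\pi(z+s(y-z))\,ds,$$
and $\Gamma(y,y)=0$. The inequality $\|fh\|_{H^q}\le C(\|f\|_\infty\|h\|_{H^q}+\|f\|_{H^q}\|h\|_\infty)$ therefore gives $\Pi^\perp(u_l)(u_l-u)\to0$ in $H^q$.

Test with $\Pi(u_l)(u_l-u)$. It follows that the bilinear form of $E_\varepsilon$, evaluated on $(u_l,u_l-u)$, tends to zero. Hence $u_l\to u$ in $H^q$.

**Regularity.** Test the equation of a critical point with $\Pi(u)\psi$, and use $\Pi^\perp(u)du=0$. This gives
$$\int\langle D^qu,D^q\psi\rangle=\sum_{j=0}^q\int f_j*\nabla^{q-j}\psi,$$
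up to lower order terms of the same kind coming from $E$. Here $*$ denotes contractions, and
$$f_0=\sum_{i=1}^{q-1}\nabla^i(\Pi(u))*\nabla^{q-i}u,\qquad f_j=\nabla^qu*\nabla^j(\Pi(u))\quad(j\ge1).$$
Suppose $u\in W^{q,p}$ with $p\ge2$. Since $q/n=\frac12+\frac1n$, the Sobolev and Hölder inequalities give $\Delta^qu\in W^{-q,\tilde p}$ whenever $\tilde p\ge2$ and $1/\tilde p>\max(0,1/p-1/n)$. Iterating, $u\in W^{q,p}$ for every finite $p$. Each further iteration gains a derivative, so $u$ is smooth.

By (2.2), the Hessian at $u$ is a coercive form plus a compact one. It is therefore Fredholm.

**Passing to the limit.** We obtain smooth critical points $u_\varepsilon$ at the min–max level $W_\varepsilon$ of $\mathfrak a$, with $\operatorname{Ind}(u_\varepsilon)\le d\le\operatorname{Ind}^+(u_\varepsilon)$. We have $E_\varepsilon\ge E$, and $E_\varepsilon\to E$ uniformly on each cycle. Hence $W_\varepsilon\to W(\mathfrak a)$.

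By Theorem 1(c) or (d), the neck lengths are bounded along a sequence $\varepsilon_k\to0$. Theorem 1(b) gives the required tree.

For the last assertion, note that nonconstant bubbles have energy bounded below, by Lemma 2.1(ii) and (2.1). Constant bubbles have at least two children. So, for any target, a tree of energy at most $\Lambda$ has a bounded number of vertices. Corollary 2 then gives
$$E(\mathcal T)\le\Lambda\quad\Longrightarrow\quad\sum_i\operatorname{Ind}^+(\varphi_i)\le C(\Lambda).\tag{6.1}$$
For homogeneous $N$, it follows that $W(\mathfrak a)\le\Lambda$ forces $d\le C(\Lambda)$. ∎

## 7. Proof of Theorem 4

### Part (a)

Pull back a bump volume form from the $S^n$ factor of the first summand, and one from the $S^{n+1}$ factor of the second. Perform the connected sum away from their supports. This gives closed forms $\mu$ and $\nu$ on $N$, of degrees $n$ and $n+1$, with $\mu\wedge\nu=0$.

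Fix $y_0$ in the connecting tube. Choose smooth maps $f:B^n\to N$ and $G:B^n\times[0,1]\to N$, equal to $y_0$ near the boundaries, such that
$$\int f^*\mu=\int G^*\nu=1.$$
We may take $f$ to avoid $\operatorname{supp}\nu$ and $G$ to avoid $\operatorname{supp}\mu$. We also regard $G$ as a map on $S^n\times S^1$.

**The cycles.** For $z=(z_1,\dots,z_j)\in(S^n)^j$, let $c_z:[0,1]\to N$ be the concatenation of the loops $G(z_l,\cdot)$. Put $Z_j=(S^n)^j\times S^1$. Fix three disjoint coordinate unit balls in the domain $S^n$. For $(z,s)\in Z_j$, define $u_{z,s}$ to be $y_0$ outside these balls, and as follows inside them.

- On the first ball, use $f(e^Tx)$ for $|x|\le e^{-T}$, and $c_z(-T^{-1}\log|x|)$ for $e^{-T}\le|x|\le1$.
- On the second, use $f$ with the opposite orientation.
- On the third, use $G(\cdot,s)$.

The annulus in the first ball has energy at most $C_j/T$. The remaining energy is bounded independently of $j$ and $T$. Choosing $T=T(j)$ large gives classes $\mathfrak a_j\in H_{nj+1}(X;\mathbb R)$ with uniformly bounded widths.

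**The classes are nonzero.** We construct a closed form that detects them, using a parametrised version of Whitehead's integral formula for the Hopf invariant.

All the maps $u_{z,s}$ lie in the union of components of $X$ on which $\int u^*\mu=0$. Let $\Phi:U\times S^n\to N$ be any smooth family of such maps, where $U$ is a manifold or a simplex.

Let $\mathcal K$ be the Hodge homotopy operator of $S^n$, applied fibrewise with the usual tensor product sign. Then $d\mathcal K+\mathcal Kd$ is the identity minus the fibrewise harmonic projection. Put $\vartheta=\mathcal K\Phi^*\mu$. The fibre integral of $\Phi^*\mu$ vanishes, so
$$d\vartheta=\Phi^*\mu-\mu_0,$$
where $\mu_0$ is pulled back from $U$. Define forms on $U$ by fibre integration:
$$\zeta=\int_{S^n}\Phi^*\nu,\qquad h=\int_{S^n}\vartheta\wedge\Phi^*\nu .$$
The form $\zeta$ is a closed $1$-form, and $h$ has the even degree $n$. Since $\mu\wedge\nu=0$, we have $dh=\pm\mu_0\wedge\zeta$. As $\zeta\wedge\zeta=0$, it follows that
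$$d(\zeta\wedge h^j)=0.$$
The construction is natural in $U$. Smoothing chains and applying Stokes' theorem shows that $\zeta\wedge h^j$ integrates to zero on every smooth cycle that bounds in $X$.

Now take $U=Z_j$ with our family. Here $\Phi^*\mu$, and hence $\vartheta$, is pulled back from the domain $S^n$. On the long annulus, $\vartheta$ has integral $\pm1$ over each concentric sphere.

Only the annulus contributes to $h$. Indeed, on the third ball the integrand has degree $2n$ and depends on only $n+1$ variables. Therefore
$$h=\pm\sum_{l=1}^j\operatorname{pr}_l^*\tau,\qquad\tau=\int_0^1G^*\nu,\qquad\int_{S^n}\tau=\pm1.$$
Only the third ball contributes to $\zeta$, because on the annulus the maps depend on just one domain variable. So $\zeta$ is pulled back from $S^1$ and has integral $\pm1$. Since $n$ is even,
$$\int_{Z_j}\zeta\wedge h^j=\pm j!\ne0.$$
Thus $\mathfrak a_j\ne0$. The last assertion of (a) follows from (6.1).

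### Part (b) for (V)

By Sha–Yang [SY], connected sums of copies of $S^a\times S^b$, with $a,b\ge2$, carry metrics of positive Ricci curvature. Give $N$ such a metric and embed it isometrically.

Apply Theorem 3 to $\mathfrak a_j$. The resulting trees have bounded energy and a bounded number of edges. Each geodesic has nullity at most $\dim N$. By (6.1),
$$\sum_e\operatorname{Ind}(\gamma_e)\ge nj-C,\qquad\sum_i\operatorname{Ind}^+(\varphi_i)\le C,$$
with $C$ independent of $j$. By Theorem 1(b), the approximating critical points have index at least $nj-C$. This violates (1.1) by an amount tending to infinity with $j$.

### Part (b) for (SU)

Let $Y$ be a smooth complex cubic surface. It is simply connected and, by Yau's theorem, has a Kähler metric $g_Y$ of positive Ricci curvature. It contains disjoint lines $\mathsf l_1,\mathsf l_2$, each of self-intersection $-1$.

By [SU], there is a smooth minimiser $u_k:S^2\to Y$ of $E_k$ in the homotopy class $[\mathsf l_1]+[\mathsf l_2]$. Its index is zero. Theorem 1(c) and (b) therefore give a limit tree, with no energy lost in the necks.

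Joining the two lines by a conformally long neck shows that
$$\limsup E_k(u_k)\le\operatorname{Area}(\mathsf l_1)+\operatorname{Area}(\mathsf l_2).$$
The right side is the integral of the Kähler form over the class, and $E\le E_k$. Hence $\int|\bar\partial u_k|^2\to0$.

The vertex maps are thus holomorphic, and define an effective divisor homologous to $\mathsf l_1+\mathsf l_2$. This divisor has intersection number $-1$ with each line, so it contains both. By comparison of areas, it contains nothing else. Since the lines are disjoint, some nonconstant geodesic $\gamma_e$ leaves their union.

Choose a smooth $\psi\ge0$ on $Y$ that vanishes near the lines and is positive somewhere on $\gamma_e$. On $N=Y\times(\mathbb R/2\pi\mathbb Z)$, consider the metric
$$e^{-2\Lambda\psi(y)(1-\cos s)}g_Y+ds^2 .$$
The submanifold $Y\times\{0\}$ is totally geodesic, with induced metric $g_Y$. The functional (SU) is intrinsic, so the same maps $u_k$ are critical in $N$ and have the same limit tree.

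The numbers $\operatorname{Ind}^+(\varphi_i)$ do not depend on $\Lambda$. For nonconstant maps, this is because $\psi$ vanishes near their images. For constant maps, the number is $\dim N$. On the other hand,
$$I_{\gamma_e}(f\,\partial_s)=\int (f')^2-\Lambda\,\psi(\gamma_e)\,|\gamma_e'|^2f^2 .$$
Hence $\operatorname{Ind}(\gamma_e)\to\infty$ as $\Lambda\to\infty$. By the lower bound in Theorem 1(b), (1.1) fails by an arbitrarily large amount. ∎
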